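\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\M{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\Var{\operatorname{Var}}
\newcommand\Cov{\operatorname{Cov}}
\newcommand\rank{\operatorname{rank}}
\newcommand\tr{\operatorname{tr}}
\newcommand\op{{\operatorname{op}}}
\newcommand\eps{\varepsilon}

\begin{document}

\title[Concentration in the rank metric]{On the concentration of Wigner matrices in the rank metric, and rigidity at fixed index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an $N\times N$ random matrix with independent, sufficiently regular entries. We show that every statistic of $X$ that changes by at most one under rank one perturbations deviates from its mean by $k$ with probability $O(\exp(-ck^2/\log(2N/k)))$. The classical bound is $O(\exp(-ck^2/N))$. The estimate is of optimal order for GUE, extends to Haar measure, and fails for random sign matrices. As an application, logarithmic eigenvalue rigidity at fixed index, for these matrices and their minors, is a consequence of interlacing alone.
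\end{abstract}

\maketitle

\section{Introduction}

In this paper we show that the logarithmic concentration of the eigenvalue counts of GUE is shared by \emph{all} statistics that are stable under rank one perturbations. This remains true when the Gaussian entries are replaced by other independent entries with smooth densities.

\subsection{Eigenvalue rigidity}

For a Hermitian matrix $H$, let $\lambda_1(H)\le\lambda_2(H)\le\dots$ be its eigenvalues, and let $\cN(H,x)$ be the number of them in $(-\infty,x]$. If $H$ is an $N\times N$ GUE matrix and $x$ lies in the bulk, Gustavsson \cite{gustavsson} showed that
\begin{equation}\label{gust}
\Var \cN(H,x)=\frac{1+o(1)}{2\pi^2}\log N.
\end{equation}
Dallaporta \cite{dallaporta} showed that a bulk eigenvalue of fixed index lies $k$ mean spacings away from its classical location with probability $O(\exp(-ck^2/(k+\log N)))$. These estimates are the starting point of Tao's analysis \cite{tao} of GUE and its minors at fixed index, which is motivated by the theory of random hives \cite{nst}, \cite{narayanan}.

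Both estimates come from the determinantal structure of GUE. For other models, rigidity has been established through the resolvent and its self-consistent equations; see \cite{eyy}, \cite{blz} for Wigner matrices and \cite{bes} for randomly rotated sums. All of these arguments need a formula for the statistic under study.

\subsection{The rank metric}

There is a softer approach that needs no formula. The interlacing law gives
\begin{equation}\label{interlace}
|\cN(H,x)-\cN(H',x)|\le \rank(H-H');
\end{equation}
see \cite[Lemma 2.2]{bai}. Call a real-valued Borel function $f$ on a set of matrices \emph{rank-Lipschitz} if
$$|f(X)-f(X')|\le\rank(X-X')$$
for all $X,X'$. Such a function need not be continuous or determined by the spectrum. Examples include the eigenvalue counts of any minor, the maximum of any family of such counts, and the least rank of a perturbation that moves $X$ into a given closed set.

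If $X$ has independent entries, revealing one row at a time gives
\begin{equation}\label{classical}
\P(|f(X)-\E f(X)|\ge k)\le 2\exp(-ck^2/N);
\end{equation}
see \cite{gl}, \cite{bcc}. For Haar measure on the unitary group, Chatterjee \cite{chatterjee} obtained concentration in the rank metric at the scale $\sqrt{N\log N}$. Later improvements \cite{kargin}, \cite{mm} concern particular spectral statistics. Thus the soft approach gives fluctuations of size about $\sqrt N$, whereas \eqref{gust} has size $\sqrt{\log N}$. We will see that the smaller size is the true one in general.

\subsection{New results}

Let $N\ge2$, and let $\M$ be the space of real, complex, real symmetric, or Hermitian $N\times N$ matrices. We give $\M$ the real inner product $\langle X,Y\rangle\coloneqq\operatorname{Re}\tr X^*Y$ and the associated Hilbert--Schmidt norm $|X|$. The \emph{coordinates} $X_1,\dots,X_D$ of $X\in\M$ are the real and imaginary parts of its entries, so that $D\le 2N^2$. In the self-adjoint cases we use only the entries on or above the diagonal, and multiply the off-diagonal ones by $\sqrt2$ to make the coordinates orthonormal.

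A random matrix $X\in\M$ is \emph{$\Lambda$-regular} if its coordinates are independent, and each has a density $e^{-V_j}$ with $V_j\in C^5(\R)$ that obeys
$$\|V_j^{(r)}\|_\infty\le\Lambda\qquad(r=2,3,4,5)$$
as well as a logarithmic Sobolev inequality with constant $\Lambda$. The coordinates need not be identically distributed, and their means are arbitrary. Examples include GOE, GUE, the Ginibre ensembles, and matrices whose coordinates are a standard Gaussian plus an independent bounded variable (see \cite{zimmermann}). For $p\ge1$, write
$$\Psi(p)\coloneqq\sqrt{p\log(2+N^2/p)}.$$
Our asymptotic notation is explained in Section \ref{notation-sec}.

\begin{theorem}[Concentration in the rank metric]\label{main}
Let $X$ be $\Lambda$-regular and let $f\colon\M\to\R$ be rank-Lipschitz. Then
\begin{equation}\label{moment}
\|f(X)-\E f(X)\|_p\ll_\Lambda\Psi(p)
\end{equation}
for all $p\ge1$. Consequently, for $1\le k\le N$,
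\begin{equation}\label{tail}
\P(|f(X)-\E f(X)|\ge k)\ll\exp\left(-\frac{c_\Lambda k^2}{\log(2N/k)}\right).
\end{equation}
\end{theorem}

In particular, typical fluctuations are $O_\Lambda(\sqrt{\log N})$, and a deviation of size $\delta N$ has probability $O(\exp(-c_{\Lambda,\delta}N^2))$. The exponent in \eqref{tail} has the form found in \cite{mnsv} for the number of positive eigenvalues of the Gaussian ensembles.

The proof rests on the following estimate, in which $N$ does not appear.

\begin{theorem}[Dimension-free covariance bound]\label{cov}
Let $X$ and $f$ be as in Theorem \ref{main}.
\begin{itemize}
\item[(i)] If $h\in C^1(\M)$ and $h(X)$, $\nabla h(X)$ are square integrable, then
$$|\Cov(f(X),h(X))|\ll_\Lambda\|\nabla h(X)\|_2.$$
\item[(ii)] For every $\Delta\in\M$, we have $|\E f(X+\Delta)-\E f(X)|\ll_\Lambda|\Delta|$.
\end{itemize}
\end{theorem}

For comparison, taking $f(X)=\cN(A+X,x)$ and $\Delta$ a multiple of the identity in (ii) gives the optimal Wegner estimate, uniformly in $A$, that was proved for Gaussian $X$ in \cite{apsss}.

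The full range of deviations in Theorem \ref{main} transfers to the compact groups.

\begin{theorem}[Haar measure]\label{haar}
The estimates \eqref{moment}, \eqref{tail} hold, with absolute constants, when $X$ is Haar distributed on $O(N)$ or $U(N)$ and $f$ is a rank-Lipschitz function on that group.
\end{theorem}

The function $\Psi$ cannot be improved, and some regularity of the entries is necessary.

\begin{proposition}[Sharpness]\label{sharp}
Let $N$ be large, and let $C\sqrt{\log N}\le k\le cN$ for suitable absolute constants $C,c>0$.
\begin{itemize}
\item[(i)] The number of eigenvalues of a Haar unitary matrix in the upper half-circle exceeds its mean by at least $k$ with probability at least $\exp(-O(k^2/\log(2N/k)))$.
\item[(ii)] For GUE and $p=k^2/\log(2N/k)$, there is a rank-Lipschitz $f$ with $\|f(X)-\E f(X)\|_p\gg\Psi(p)$.
\item[(iii)] If $X$ is uniform on $\{-1,1\}^{N\times N}$, there is a rank-Lipschitz $f$ with $\Var f(X)\gg\sqrt N$.
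\end{itemize}
\end{proposition}

We have not tried to minimize the number of derivatives in the definition of regularity.

We now describe the proofs. Given a unit vector $\Delta\in\M$, we construct a random matrix $R$ of rank at most two with mean $\Delta$. For a small constant $\theta$, the law of $X+\theta R$ agrees to first order with that of $X+\theta\Delta$, even though $|R|$ may be as large as $\sqrt N$. This comparison is a variant of the second moment method for spiked models below the detection threshold \cite{mrz}, \cite{pwbm}, \cite{kwb}; our treatment of non-Gaussian noise uses the translation function of \cite{pwbm}. Since $f$ can barely distinguish $X+\theta R$ from $X$, its correlation with $\langle X,\Delta\rangle$ is bounded up to a higher order error. Eldan's stochastic localization \cite{eldan} controls that error by the very quantity being estimated, and this proves Theorem \ref{cov}.

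It follows that each dyadic scale of the randomness contributes $O(1)$ to the variance. There are infinitely many scales, and the second task is to discard the fine ones. For the $p$th moment we resample $O(\sqrt p)$ rows and columns in random bases, which changes $f$ by $O(\sqrt p)$. We show that this suppresses the fine scales in $L^p$, using a smoothing estimate for averages over rank one directions.

\subsection{Application to minors and to rigidity at fixed index}

In this subsection, $X$ is as in Theorem \ref{main} or Theorem \ref{haar}, and constants may depend on $\Lambda$. The geometric form of our results is as follows.

\begin{corollary}[Isoperimetry]\label{iso}
Let $p\ge1$, and let $E,F$ be closed sets that each contain $X$ with probability at least $e^{-p}$. Then there are $Y\in E$ and $Y'\in F$ with $\rank(Y-Y')\ll\Psi(p)$.
\end{corollary}

For instance, any two such sets of probability $e^{-o(N^2)}$ are within rank $o(N)$ of each other. For this conclusion, \eqref{classical} requires probability $e^{-o(N)}$.

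For $L\ge1$, call a Borel map $\Phi$ with values in the Hermitian matrices of some fixed size \emph{$L$-stable} if
$$\rank(\Phi(Y)-\Phi(Y'))\le L\rank(Y-Y')$$
for all $Y,Y'$. In the self-adjoint case, each principal minor of $A+X$ is $1$-stable. Each principal minor of $A+XBX^*$, which for Haar $X$ is the matrix of the randomized Horn problem, is $2$-stable. Here $A,B$ are arbitrary Hermitian matrices.

\begin{corollary}[Rigidity]\label{rigid}\
\begin{itemize}
\item[(i)] For any finite family of $L$-stable maps $\Phi_\alpha$ and real numbers $x_\alpha,b_\alpha$, the variable
$$\frac1L\max_\alpha\left(\cN(\Phi_\alpha(X),x_\alpha)-b_\alpha\right)$$
obeys \eqref{moment} and \eqref{tail}, with constants independent of the family.
\item[(ii)] Let $\Phi$ be $L$-stable, and let $m_i$ be a median of $\lambda_i(\Phi(X))$, with $m_i=\pm\infty$ for indices out of range. Then for all $i$ and $k\ge1$,
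$$\P\left(\lambda_i(\Phi(X))\notin[m_{i-k},m_{i+k}]\right)\ll\exp\left(-\frac{ck^2}{L^2\log N}\right).$$
\end{itemize}
\end{corollary}

Part (i) is an analogue of the Borell inequality for suprema of Gaussian processes. It shows, for example, that the largest number of negative eigenvalues among the exponentially many principal minors of size $\lfloor N/2\rfloor$ of a regular Wigner matrix has variance $O(\log N)$.

By (ii) and the union bound, outside an event of probability $O(N^{-10})$, every eigenvalue of every top left minor of $A+X$ or $A+XBX^*$ is within $O(\log N)$ indices of its median position. No bulk condition or assumption on $A,B$ is needed. The method does not locate the medians, and it does not reproduce the bounds on individual gaps in \cite{tao}.

\section{Notation}\label{notation-sec}

We write $Y\ll Z$, $Z\gg Y$, or $Y=O(Z)$ if $|Y|\le CZ$ for an absolute constant $C$, and $Y\asymp Z$ if $Y\ll Z\ll Y$. Subscripts record any further dependence of the constant. The letters $C,c$ denote positive constants that may change from line to line. We write $\|Z\|_p\coloneqq(\E|Z|^p)^{1/p}$, and $\|\cdot\|_\op$ for the operator norm.

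A rank-Lipschitz function has oscillation at most $N$. The class of such functions on $\M$ is preserved by translations and dilations of the argument, and by averaging. We use this without further comment.

We also use the following standard facts.
\begin{itemize}
\item[(F1)] The logarithmic Sobolev inequality tensorizes. If it holds for $X$ with constant $\Lambda$, then $\Var h(X)\ll_\Lambda\|\nabla h(X)\|_2^2$, and $\|h(X)-\E h(X)\|_p\ll_\Lambda\sqrt p$ for $1$-Lipschitz $h$. See \cite[Chapter 5]{bgl}.
\item[(F2)] A probability density $e^{-V}$ with $\nabla^2V\ge\rho>0$ obeys $\Var h\le\rho^{-1}\E|\nabla h|^2$. See \cite[Chapter 4]{bgl}.
\item[(F3)] An increment of a continuous martingale over which the quadratic variation is at most $\sigma^2$ has $L^p$ norm $O(\sigma\sqrt p)$.
\item[(F4)] (Carbery--Wright \cite{cw}) If $Q$ is a non-zero polynomial of degree at most $d$ in independent standard Gaussians, then $\P(|Q|\le\delta\|Q\|_2)\ll d\,\delta^{1/d}$.
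\end{itemize}

Finally we recall stochastic localization \cite{eldan}, in the form given in \cite{em}. Let $X\in\M$ have a law $\mu$ with sub-Gaussian tails. Set $Y_s\coloneqq sX+B_s$, where $B$ is an independent standard Brownian motion in $\M$. The law of $X$ given $(Y_r)_{r\le s}$ is
$$\mu_s(dx)\propto\exp\left(\langle Y_s,x\rangle-s|x|^2/2\right)\mu(dx).$$
There is a Brownian motion $W$ such that, for each $h\in L^2(\mu)$, the martingale $M^h_s\coloneqq\int h\,d\mu_s$ obeys
\begin{equation}\label{sde}
dM_s^h=\langle\Cov_{\mu_s}(h,x),dW_s\rangle.
\end{equation}
Here $\Cov_{\mu_s}(h,x)\in\M$ is the vector of covariances of $h$ with the coordinates. Since $Y_s/s\to X$, we have $M^h_s\to h(X)$ in $L^2$, and hence
\begin{equation}\label{polar}
\Cov_\mu(f,h)=\int_0^\infty\E\langle\Cov_{\mu_s}(f,x),\Cov_{\mu_s}(h,x)\rangle\,ds.
\end{equation}

\section{Random perturbations of bounded rank}

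We first write an arbitrary unit vector as the mean of a low rank random matrix whose independent copies have small overlap.

\begin{lemma}[Choice of spike]\label{spike}
Let $\Delta\in\M$ with $|\Delta|=1$. There is a random $R\in\M$, taking finitely many values, with the following properties. Here $R'$ is an independent copy of $R$.
\begin{itemize}
\item[(i)] $\rank R\le2$ and $\E R=\Delta$.
\item[(ii)] $\E\exp|\langle b,R\rangle|\ll1$ for all $b\in\M$ with $|b|\le1$.
\item[(iii)] $\E\exp(|\langle R,TR'\rangle|/8)\ll1$ for all linear $T\colon\M\to\M$ with $\|T\|_\op\le2$.
\item[(iv)] $\E\sum_{j=1}^DR_j^4\ll1$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a singular value decomposition $\Delta=\sum_l\sigma_ly_lz_l^*$, with real vectors if $\M$ consists of real matrices. Then $\sum_l\sigma_l^2=1$. With independent uniform signs $\xi_l$, set
$$u\coloneqq\sum_l\sqrt{\sigma_l}\,\xi_ly_l,\qquad v\coloneqq\sum_l\sqrt{\sigma_l}\,\xi_lz_l,\qquad \tilde R\coloneqq uv^*.$$
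Let $R$ be the orthogonal projection of $\tilde R$ to $\M$, which is either $\tilde R$ or $(\tilde R+\tilde R^*)/2$. Then (i) holds.

For an independent copy we have $\langle\tilde R,\tilde R'\rangle=(\sum_l\sigma_l\xi_l\xi_l')^2$. Tensor powers of an orthogonal projection are contractions, and the even moments of a sign are at most those of a standard Gaussian. Hence, with tensor powers taken over $\R$,
$$|\E R^{\otimes d}|^2\le|\E\tilde R^{\otimes d}|^2=\E\Big(\sum_l\sigma_l\xi_l\xi_l'\Big)^{2d}\le2^dd!.$$
This gives $|\E\langle b,R\rangle^d|\le(2^dd!)^{1/2}$ and $|\E\langle R,TR'\rangle^d|\le4^dd!$. Summing the series for $\cosh$ proves (ii) and (iii).

By the Cauchy--Schwarz and Khintchine inequalities, $\E|u_a|^4|v_b|^4\ll(\E|u_a|^2)^2(\E|v_b|^2)^2$. The numbers $\E|u_a|^2$ are the diagonal entries of $\sum_l\sigma_ly_ly_l^*$, so their squares sum to at most one. The same is true for $v$. Summing in $a,b$ gives (iv).
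\end{proof}

For $0<\eps\le1/4$, let $\cP(\eps)$ be the class of product probability measures on $\M$ whose coordinate densities $e^{-V_j}$, with $V_j\in C^5(\R)$, obey
$$\|V_j''-1\|_\infty\le\eps,\qquad\|V_j^{(r)}\|_\infty\le\eps\quad(r=3,4,5).$$
Translating a standard Gaussian by $\theta\Delta$ multiplies its density by $1+\theta\langle x,\Delta\rangle$ to first order. The next lemma obtains the same effect from a perturbation of bounded rank.

\begin{lemma}[A spike imitates a translation]\label{imitate}
There are absolute constants $0<\eps\le1/4$ and $\theta>0$ with the following property. Let $X$ have law $\mu\in\cP(\eps)$, and let $|\Delta|=1$. Then there is a random $R\in\M$ of rank at most two, independent of $X$, such that $X+\theta R$ has a density $L\in C^1\cap L^2(\mu)$ with respect to $\mu$ obeying
$$\|\nabla L-\theta\Delta\|_{L^2(\mu)}\le\theta/8.$$
\end{lemma}

\begin{proof}
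Let $K$ be a large constant. Take the matrix from Lemma \ref{spike}, and let $R$ have its law conditioned on the event $\sum_jR_j^4\le K$. The discarded event has probability $O(1/K)$. Thus parts (ii) and (iii) of that lemma remain true. By (ii) and Cauchy--Schwarz, applied in each unit direction,
\begin{equation}\label{mean-R}
|\E R-\Delta|\ll K^{-1/2}.
\end{equation}
We take $\theta$ small depending on $K$; in particular $|\theta R_j|\le1$ for all $j$.

After a translation we may assume that each $V_j$ is minimized at the origin. Then $V_j'(s)=O(|s|)$, and the $j$th marginal $\mu^j$ has density $O(e^{-s^2/4})$. For $|a|\le1$, put
$$\ell_j(a,s)\coloneqq e^{V_j(s)-V_j(s-a)},\qquad q_j(a,s)\coloneqq V_j'(s)-V_j'(s-a).$$
The density of $X+\theta R$ with respect to $\mu$ and its derivatives are
\begin{align*}
L(x)&=\E\prod_i\ell_i(\theta R_i,x_i),\\
\partial_jL(x)&=\E\, q_j(\theta R_j,x_j)\prod_i\ell_i(\theta R_i,x_i).
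\end{align*}
On $[-1,1]^2$ define
\begin{align*}
\kappa_j(a,b)&\coloneqq\int\ell_j(a,s)\ell_j(b,s)\,d\mu^j(s),\\
\omega_j(a,b)&\coloneqq\frac1{\kappa_j(a,b)}\int q_j(a,s)q_j(b,s)\ell_j(a,s)\ell_j(b,s)\,d\mu^j(s).
\end{align*}
Independence of the coordinates gives
\begin{equation}\label{second}
\int|\nabla L|^2\,d\mu=\E\exp\Big(\sum_j\log\kappa_j(\theta R_j,\theta R_j')\Big)\sum_j\omega_j(\theta R_j,\theta R_j').
\end{equation}

The functions $\ell_j,q_j$ and their first four derivatives in $a$ are $O(e^{C|s|})$, and $\ell_j\gg e^{-C|s|}$. Hence $\kappa_j\asymp1$, so $L\in L^2(\mu)$, and both $\log\kappa_j$ and $\omega_j$ have $C^4$ norm $O(1)$. These two functions are symmetric and vanish when $a=0$ or $b=0$. Taylor expansion therefore gives
\begin{align*}
\log\kappa_j(a,b)&=I_jab+\beta_j(a^2b+ab^2)+O(a^4+b^4),\\
\omega_j(a,b)&=J_jab+\beta_j'(a^2b+ab^2)+O(a^4+b^4),
\end{align*}
where $\beta_j,\beta_j'=O(1)$ and
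$$I_j=\int(V_j')^2\,d\mu^j=\int V_j''\,d\mu^j,\qquad J_j=\int(V_j'')^2\,d\mu^j.$$
The diagonal operators $I,J$ with these entries have norm at most $2$, and differ from the identity by $O(\eps)$ in operator norm.

Now substitute $(a,b)=(\theta R_j,\theta R_j')$ and sum in $j$. The quartic errors total $O(\theta^4K)$. The vector $(\beta_jR_j^2)_j$ has norm $O(\sqrt K)$, so after conditioning on $R$ we can control $\sum_j\beta_jR_j^2R_j'$ by Lemma \ref{spike}(ii). The other cubic terms are treated in the same way, and the quadratic terms are covered by Lemma \ref{spike}(iii). We obtain
$$\sum_j\log\kappa_j=\theta^2Z_1,\qquad\sum_j\omega_j=\theta^2\langle R,JR'\rangle+\theta^3Z_2,$$
where
$$\E\exp\left(c_K(|Z_1|+|Z_2|+|\langle R,JR'\rangle|)\right)\ll_K1.$$
Inserting this in \eqref{second} and using \eqref{mean-R}, we find for small $\theta$ that
\begin{equation}\label{grad-two}
\begin{split}
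\int|\nabla L|^2\,d\mu&=\theta^2\langle\E R,J\,\E R\rangle+O_K(\theta^3)\\
&=\theta^2\left(1+O(\eps+K^{-1/2})+O_K(\theta)\right).
\end{split}
\end{equation}

On the other hand,
$$\int\partial_jL\,d\mu=\E\int\left(V_j'(s+\theta R_j)-V_j'(s)\right)d\mu^j(s)=\theta I_j\E R_j+O(\theta^2\E R_j^2).$$
Since $\sum_j(\E R_j^2)^2\le K$, it follows that
$$\int\langle\nabla L,\Delta\rangle\,d\mu=\theta\left(1+O(\eps+K^{-1/2})+O_K(\theta)\right).$$
Together with \eqref{grad-two}, this yields
$$\|\nabla L-\theta\Delta\|_{L^2(\mu)}^2=\theta^2\left(O(\eps+K^{-1/2})+O_K(\theta)\right).$$
Choose $K$ large and $\eps$ small, and then choose $\theta$ small.
\end{proof}

\section{The covariance estimate}\label{cov-sec}

From now on, $\eps$ and $\theta$ are the constants from Lemma \ref{imitate}. Let $A$ be the supremum of $|\Cov_\mu(f,x)|$ over all $\mu\in\cP(\eps)$ and all rank-Lipschitz $f\colon\M\to\R$. By (F2) we have $A\ll N$; in particular $A$ is finite.

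\begin{proposition}\label{boot}
We have $A\ll1$. Moreover, if $\mu\in\cP(\eps)$, $f$ is rank-Lipschitz, and $h\in C^1$ with $h,\nabla h\in L^2(\mu)$, then
\begin{equation}\label{dual}
|\Cov_\mu(f,h)|\le4A\|\nabla h\|_{L^2(\mu)}.
\end{equation}
\end{proposition}

\begin{proof}
We prove \eqref{dual} first. The image of $\mu_s$ under $x\mapsto\sqrt{1+s}\,x$ again lies in $\cP(\eps)$, whatever the value of $Y_s$. By dilation invariance of the rank-Lipschitz class,
$$|\Cov_{\mu_s}(f,x)|\le A(1+s)^{-1/2}.$$
The potential of $\mu_s$ has Hessian at least $(1+s)/2$. Applying (F2) to $h$ and to linear functions gives
$$|\Cov_{\mu_s}(h,x)|\le\frac2{1+s}\|\nabla h\|_{L^2(\mu_s)}.$$
Also $\E\|\nabla h\|_{L^2(\mu_s)}\le\|\nabla h\|_{L^2(\mu)}$ by Jensen's inequality. Since $\int_0^\infty2(1+s)^{-3/2}\,ds=4$, the bound \eqref{dual} follows from \eqref{polar}.

Now let $|\Delta|=1$, and take $R,L$ from Lemma \ref{imitate}. As $R$ has rank at most two,
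$$|\Cov_\mu(f,L)|=|\E f(X+\theta R)-\E f(X)|\le2.$$
Applying \eqref{dual} to $h(x)=L(x)-\theta\langle x,\Delta\rangle$, we deduce that
$$\theta\,|\langle\Cov_\mu(f,x),\Delta\rangle|\le2+4A\cdot\frac\theta8.$$
Taking the supremum over $\Delta,\mu,f$ gives $\theta A\le2+\theta A/2$, so $A\le4/\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cov}]
Let $\mu$ be the law of $X$, and allow constants to depend on $\Lambda$. Set $s_0\coloneqq\max(1,\Lambda/\eps)$. For $s\ge s_0$ and any value of $Y_s$, the image of $\mu_s$ under $x\mapsto\sqrt s\,x$ lies in $\cP(\eps)$. Thus
\begin{equation}\label{speed}
|\Cov_{\mu_s}(f,x)|\ll s^{-1/2}\qquad(s\ge s_0).
\end{equation}
The variable $M_{s_0}^f$ is a function of $Y_{s_0}=s_0X+B_{s_0}$, and the gradient of that function is $\Cov_{\mu_{s_0}}(f,x)=O(1)$. Applying (F1) to the pair $(X,B_{s_0})$, we get
\begin{equation}\label{coarse}
\|M_{s_0}^f-\E f(X)\|_p\ll\sqrt p.
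\end{equation}
Now split
$$\Cov_\mu(f,h)=\Cov(M^f_{s_0},M^h_{s_0})+\E\Cov_{\mu_{s_0}}(f,h).$$
By \eqref{coarse} and (F1), the first term is $\ll(\Var h(X))^{1/2}\ll\|\nabla h(X)\|_2$. The second term obeys the same bound by \eqref{dual} and rescaling. This proves (i).

For (ii), differentiating the density gives
$$\frac d{dt}\E f(X+t\Delta)=\Cov(f(X+t\Delta),h(X)),\qquad h(x)\coloneqq\sum_j\Delta_jV_j'(x_j).$$
Since $|\nabla h|\le\Lambda|\Delta|$, the claim follows by applying (i) and integrating over $0\le t\le1$.
\end{proof}

\section{Averages over rank one directions}

The next lemma says that an average of rapidly oscillating plane waves, taken over all rank one directions, is small. It is essential that this holds for moments up to a constant multiple of the dimension $m^2$.

\begin{lemma}[Smoothing estimate]\label{smooth}
Let $m,p$ be positive integers with $18p\le m^2$, and let $0<\delta\le1$. For unit vectors $u,v\in\R^m$, let $\phi_{u,v}\in C^1(\R)$ be a jointly measurable family with $|\phi_{u,v}|\le\delta$ and $|\phi_{u,v}'|\le1$. Let $B$ be a real $m\times m$ matrix of independent standard Gaussians. Then
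$$\left\|\E_{u,v}\,\phi'_{u,v}(u^TBv)\right\|_p\ll\delta^{1/12},$$
where $\E_{u,v}$ averages over independent uniform unit vectors.
\end{lemma}

\begin{proof}
We begin in three dimensions. For a three-dimensional subspace $S\subset\R^m$ and a unit vector $v$, define
$$F_{S,v}(y)\coloneqq\E_{u\in S}\,\phi'_{u,v}(u\cdot y)\qquad(y\in S),$$
where $u$ is uniform on the unit sphere of $S$. Clearly $|F_{S,v}|\le1$. We claim that for every $y_0\in S$ and a standard Gaussian $g\in S$,
\begin{equation}\label{three}
\|F_{S,v}(y_0+g)\|_2\le\delta.
\end{equation}
To see this, expand $\phi_{u,v}(u\cdot y_0+s)=\sum_dc_d(u)H_d(s)$ in orthonormal Hermite polynomials, so that $\sum_dc_d(u)^2\le\delta^2$. The derivative has coefficients $\sqrt{d+1}\,c_{d+1}(u)$. Since $\E H_d(u\cdot g)H_e(u'\cdot g)=1_{d=e}(u\cdot u')^d$, the square of the left-hand side of \eqref{three} equals
$$\sum_{d\ge0}(d+1)\,\E_{u,u'\in S}\,(u\cdot u')^dc_{d+1}(u)c_{d+1}(u').$$
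In three dimensions $u\cdot u'$ is uniform on $[-1,1]$, so $\E_{u'}|u\cdot u'|^d=1/(d+1)$. By Schur's test, the $d$th term is at most $\E_uc_{d+1}(u)^2$. This proves \eqref{three}.

Let $\Pi_S$ denote the orthogonal projection to $S$. The average in the lemma equals $\E_{S,v}F_{S,v}(\Pi_SBv)$, with $S$ uniformly distributed. Its $p$th absolute moment is therefore at most
\begin{equation}\label{product}
\E\prod_{l=1}^p|F_{S_l,v_l}(\Pi_{S_l}Bv_l)|,
\end{equation}
where the $(S_l,v_l)$ are independent copies of $(S,v)$, independent of $B$. We identify $\Pi_SBv$ with the component of $B$ in $S\otimes v\coloneqq\{uv^T:u\in S\}$.

Fix $l\le p$. Condition on $(S_i,v_i)_{i<l}$ and on the component of $B$ in
$$\mathcal W\coloneqq\sum_{i<l}S_i\otimes v_i,\qquad\dim\mathcal W\le3p\le m^2/6.$$
This determines the first $l-1$ factors of \eqref{product}. It suffices to show that the $l$th factor has conditional mean $O(\delta^{1/12})$, since we can then remove the factors one at a time.

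Write $(S,v)=(S_l,v_l)$. Given this pair as well, $\Pi_SBv$ is Gaussian with some mean $y_0$. Its covariance $\Gamma$ is the compression of $\Pi_{\mathcal W^\perp}$ to $S\otimes v$, so $0\le\Gamma\le1$. When $\det\Gamma>0$, its density is at most $(\det\Gamma)^{-1/2}$ times that of $y_0+g$. By \eqref{three}, the conditional mean in question is at most
$$\E_{S,v}\min\left(1,\delta(\det\Gamma)^{-1/2}\right)\le\delta^{1/2}+\P_{S,v}(\det\Gamma\le\delta).$$

It remains to bound the last probability. The second moment operator of a uniformly random $uv^T$ is $m^{-2}$ times the identity, so
$$\E\tr(1-\Gamma)=3\dim\mathcal W/m^2\le1/2.$$
Since $\det\Gamma\ge1-\tr(1-\Gamma)$, we have $\E\det\Gamma\ge1/2$.

Generate $S$ as the span of independent standard Gaussian vectors $g_1,g_2,g_3\in\R^m$, and $v$ as the direction of a fourth one, $g_0$. Then
$$Q\coloneqq\det\left(\langle\Pi_{\mathcal W^\perp}(g_ag_0^T),g_bg_0^T\rangle\right)_{1\le a,b\le3}$$
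is a polynomial of degree $12$. We have $Q=Z\det\Gamma$, where $Z\coloneqq|g_0|^6\det(g_a\cdot g_b)_{1\le a,b\le3}$ is independent of $(S,v)$ by rotation invariance. In particular $\|Q\|_2\ge\E Q\ge\frac12\E Z$. Since $Z\le2\E Z$ with probability at least $1/2$, (F4) gives
$$\tfrac12\P(\det\Gamma\le\delta)\le\P(Q\le4\delta\|Q\|_2)\ll\delta^{1/12},$$
as required.
\end{proof}

\section{Proof of the concentration inequality}

\subsection{Gaussian matrices}

We first prove \eqref{moment} when $X=G$ is a standard Gaussian in $\M$. It is enough to treat the space of all real matrices. Indeed, for such a matrix $G$, the matrices
$$\frac{G+G^T}2\quad\text{and}\quad\frac{(1+\sqrt{-1})G+(1-\sqrt{-1})G^T}2$$
are standard Gaussians in the symmetric and Hermitian spaces. A complex standard Gaussian is obtained by combining two $N\times N$ blocks of a real $2N\times2N$ one. Each of these linear maps at most doubles the rank.

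We may take $p$ to be an integer. Put $m\coloneqq\lceil\sqrt{18p}\rceil$. If $m>N$, the claim follows from the oscillation bound, so assume $m\le N$.

Let $P_tf(x)\coloneqq\E f(x+\sqrt t\,G)$ be the heat semigroup. For bounded $f$ we have
\begin{equation}\label{heat-der}
\nabla P_tf(x)=t^{-1/2}\,\E f(x+\sqrt t\,G)G.
\end{equation}
By Proposition \ref{boot}, every rank-Lipschitz $f$ therefore obeys the pointwise bound
\begin{equation}\label{heat-grad}
|\nabla P_tf|\ll t^{-1/2}.
\end{equation}

Let $\omega=((u_i),(v_j))$ be a pair of independent uniformly random orthonormal bases of $\R^N$. We use the coordinates $x_{ij}\coloneqq u_i^Txv_j$, and write $\partial_{ij}$ for the corresponding derivatives. Let $f_\omega(x)$ be the average of $f$ when the coordinates with $\min(i,j)<m$ are replaced by independent standard Gaussians. Then $f_\omega$ is rank-Lipschitz, depends only on the $x_{ij}$ with $i,j\ge m$, and differs from $f$ by at most $2m$. Hence $F\coloneqq\E_\omega f_\omega$ is rank-Lipschitz, and
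\begin{equation}\label{kick}
|F-f|\le2m\ll\sqrt p.
\end{equation}

\begin{lemma}[Fine scales are negligible]\label{fine}
For $0<t\le1$, we have
$$\|F(G)-P_{2t}F(G)\|_p\ll Nt^{1/72}.$$
\end{lemma}

\begin{proof}
Since $P_{2t}F\to F$ boundedly and almost everywhere as $t\to0$, it suffices to show that
\begin{equation}\label{fine-goal}
\|\partial_tP_{2t}F(G)\|_p\ll Nt^{1/72-1}.
\end{equation}
The heat equation gives
$$\partial_tP_{2t}F=\E_\omega\sum_{i,j\ge m}\partial_{ij}P_tw_{ij},\qquad w_{ij}\coloneqq\partial_{ij}P_tf_\omega.$$
By \eqref{heat-grad}, we have $\sum w_{ij}^2\ll1/t$ everywhere. Put $\tau\coloneqq t^{-1/36}$, and split $w_{ij}=w_{ij}^\flat+w_{ij}^\sharp$, where
$$w_{ij}^\flat\coloneqq w_{ij}1_{|w_{ij}|\le\tau/(N\sqrt t)}.$$

We treat the large part pointwise. We have $\sum|w_{ij}^\sharp|\ll N/(\tau\sqrt t)$. For any real numbers $g_{ij}$, separating those with $|g_{ij}|\le\sqrt\tau$ and using Cauchy--Schwarz on the others gives
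$$\sum|g_{ij}||w_{ij}^\sharp|\ll\frac N{\sqrt{\tau t}}+\frac1{\sqrt t}\Big(\sum\frac{g_{ij}^4}\tau\Big)^{1/2},$$
at whatever common point the $w_{ij}^\sharp$ are evaluated. From \eqref{heat-der} we conclude that
$$\Big|\sum_{i,j\ge m}\partial_{ij}P_tw_{ij}^\sharp\Big|\ll\frac N{t\sqrt\tau}=Nt^{1/72-1},$$
which is acceptable for \eqref{fine-goal}.

For the small part, fix $i,j\ge m$ and set $\Phi_\omega\coloneqq\frac{Nt}\tau P_tw_{ij}^\flat$. Then $|\Phi_\omega|\le\sqrt t$, and $|\partial_{ij}\Phi_\omega|\le1$ by \eqref{heat-der}. Also, $\Phi_\omega$ does not depend on the coordinates $x_{ab}$ with $\min(a,b)<m$.

Condition on the two $m$-dimensional spaces
$$\mathcal U\coloneqq\operatorname{span}(u_1,\dots,u_{m-1},u_i),\qquad\mathcal V\coloneqq\operatorname{span}(v_1,\dots,v_{m-1},v_j).$$
Then $u\coloneqq u_i$ and $v\coloneqq v_j$ are independent and uniform on their unit spheres. Write $G=B+G'$, where $B$ is the component in $\mathcal U\otimes\mathcal V$, and condition on $G'$ as well. The only coordinate of $B$ on which $\Phi_\omega$ depends is $u^TBv$. Thus, if we define
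$$\phi_{u,v}(s)\coloneqq\E_\omega\left(\Phi_\omega(G'+suv^T)\mid\mathcal U,\mathcal V,u,v\right),$$
then $|\phi_{u,v}|\le\sqrt t$, $|\phi'_{u,v}|\le1$, and
$$\E_\omega\left(\partial_{ij}\Phi_\omega(G)\mid\mathcal U,\mathcal V\right)=\E_{u,v}\,\phi_{u,v}'(u^TBv).$$
By Lemma \ref{smooth} with $\delta=\sqrt t$, this has $L^p$ norm $O(t^{1/24})$ in $B$.

Integrating in $G'$, and using Minkowski's inequality in $\mathcal U,\mathcal V$, we get $\|\E_\omega\partial_{ij}\Phi_\omega(G)\|_p\ll t^{1/24}$. After summing over $i,j$, the small part contributes
$$\ll N^2\cdot\frac\tau{Nt}\cdot t^{1/24}=Nt^{1/72-1}$$
to the left-hand side of \eqref{fine-goal}.
\end{proof}

Now choose $t\coloneqq(\sqrt p/N)^{72}\le1$. By \eqref{kick} and Lemma \ref{fine},
$$\|f(G)-P_{2t}F(G)\|_p\ll\sqrt p.$$
Realize $G$ as $B_1$ for a standard Brownian motion $(B_s)$ in $\M$. The process $P_{2t+1-s}F(B_s)$, $0\le s\le1$, is a martingale. By \eqref{heat-grad}, its quadratic variation is
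$$\ll\int_0^1\frac{ds}{2t+1-s}\ll\log(2+N^2/p).$$
By (F3), $f(G)$ is within $O(\Psi(p))$ in $L^p$ of the constant $P_{2t+1}F(0)$, and hence of its mean. This proves \eqref{moment} for Gaussian matrices.

\subsection{General entries}

Let $X$ be $\Lambda$-regular with law $\mu$, and allow constants to depend on $\Lambda$. Let $s_0$ be as in Section \ref{cov-sec}, and put $s_1\coloneqq s_0+N^2/p$. We split
$$f(X)-\E f(X)=\left(M_{s_0}^f-\E f(X)\right)+\left(M_{s_1}^f-M_{s_0}^f\right)+\left(f(X)-M_{s_1}^f\right).$$
The first term is controlled by \eqref{coarse}. By \eqref{sde} and \eqref{speed}, the second has quadratic variation $O(\log(s_1/s_0))$, so its $L^p$ norm is $O(\Psi(p))$ by (F3).

For the third term, condition on $Y_{s_1}$. Dilate $\mu_{s_1}$ by $\sqrt{s_1}$ and translate its mode to the origin. Call the resulting measure $\nu$, and let $\tilde f$ be the rank-Lipschitz function corresponding to $f$ under this change of variables. The Hessian of the potential of $\nu$ is within $\delta\coloneqq\Lambda/s_1\le1/4$ of the identity. If $\gamma$ is the standard Gaussian measure, it follows that
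$$\frac{d\nu}{d\gamma}(x)\le(1+\delta)^{D/2}e^{\delta|x|^2/2}.$$
Therefore $\|d\nu/d\gamma\|_{L^2(\gamma)}\le e^{O(\delta D)}\le e^{O(p)}$. By Cauchy--Schwarz and the Gaussian case,
$$\Big\|\tilde f-\int\tilde f\,d\gamma\Big\|_{L^p(\nu)}\le\Big\|\frac{d\nu}{d\gamma}\Big\|_{L^2(\gamma)}^{1/p}\Big\|\tilde f-\int\tilde f\,d\gamma\Big\|_{L^{2p}(\gamma)}\ll\Psi(p).$$
At the cost of a factor of two, we may recenter at $\int\tilde f\,d\nu=M_{s_1}^f$. The bound is uniform in $Y_{s_1}$, and \eqref{moment} follows.

To deduce \eqref{tail}, take $p=ck^2/\log(2N/k)$ with $c$ small. If $p<1$ there is nothing to prove. Otherwise $\Psi(p)^2\ll c\log(1/c)\,k^2$, so \eqref{moment} gives $\|f(X)-\E f(X)\|_p\le k/e$ once $c$ is small enough. Markov's inequality then bounds the probability in \eqref{tail} by $e^{-p}$. This completes the proof of Theorem \ref{main}.

\section{Haar measure}\label{haar-sec}

We now prove Theorem \ref{haar}. Let $\mathfrak g$ be the Lie algebra of the group. For $U(N)$, let $G$ be a standard Gaussian Hermitian matrix and set $K\coloneqq\sqrt{-1}\,G/\sqrt N$. For $O(N)$, let $G$ be a standard Gaussian real matrix and set $K\coloneqq(G-G^T)/(2\sqrt N)$. In both cases $\sqrt NK$ is a standard Gaussian in $\mathfrak g$, and $\E\|K\|_\op^4\ll1$.

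The Cayley transform
$$\mathcal C(K)\coloneqq(1+K)(1-K)^{-1}=2(1-K)^{-1}-1$$
takes values in the group. By the resolvent identity, $\rank(\mathcal C(K)-\mathcal C(K'))=\rank(K-K')$. Thus for each fixed group element $U$, the function $G\mapsto\frac12f(U\mathcal C(K))$ is rank-Lipschitz. Define
$$g(U)\coloneqq\E f(U\mathcal C(K)).$$
We claim that
\begin{equation}\label{g-lip}
|g(Ue^\Xi)-g(U)|\ll\sqrt N\,|\Xi|\qquad(\Xi\in\mathfrak g).
\end{equation}

Consider the vector field $Z(K)\coloneqq\frac12(1-K)\Xi(1+K)$ on $\mathfrak g$. The derivative of $\mathcal C$ along $Z$ is $\Xi\,\mathcal C(K)$. Let
$$h\coloneqq N\langle K,Z\rangle-\operatorname{div}Z$$
be the Gaussian divergence of $Z$. For smooth $f$, integration by parts gives
\begin{equation}\label{ibp}
g(Ue^\Xi)-g(U)=\int_0^1\E\, f(Ue^{s\Xi}\mathcal C(K))\,h\ ds.
\end{equation}
Both sides are integrals of $f$ against finite signed measures on the group, so \eqref{ibp} holds for all bounded Borel $f$.

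The variable $h$ has mean zero, and another integration by parts gives
$$\E h^2=N\E|Z|^2+\E\tr\left((\nabla Z)^2\right)\le N\E|Z|^2+\E|\nabla Z|^2.$$
We have $|Z|\le(1+\|K\|_\op)^2|\Xi|$. The derivative of $Z$ in a direction $H$ is
$$\tfrac12\left((1-K)\Xi H-H\Xi(1+K)\right).$$
As $H$ ranges over an orthonormal basis of $\mathfrak g$, both $\sum_H|HM|^2$ and $\sum_H|MH|^2$ are at most $2N|M|^2$ for any matrix $M$. Hence $\E h^2\ll N|\Xi|^2$.

Since $h$ is a polynomial of degree at most three in $G$, its Hermite expansion gives $\|\nabla_Gh\|_2\le\sqrt3\|h\|_2\ll\sqrt N|\Xi|$. Theorem \ref{cov}(i) now bounds the integrand of \eqref{ibp} by $O(\sqrt N|\Xi|)$, which proves \eqref{g-lip}.

Any two points in the same component of the group can be written as $U$ and $Ue^\Xi$ with $|\Xi|\le\frac\pi2|Ue^\Xi-U|$. So $g$ is $O(\sqrt N)$-Lipschitz on each component. On $SO(N)$ and $U(N)$, an $L$-Lipschitz function deviates from its mean by $r$ with probability $O(\exp(-cNr^2/L^2))$; see \cite[Theorem 5.17]{meckes}. Moreover, multiplication by a reflection changes $g$ by at most one, so the means of $g$ on the two components of $O(N)$ differ by at most one. Thus $\|g(U)-\E g(U)\|_p\ll\sqrt p$ for Haar distributed $U$.

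If $U$ is Haar distributed and independent of $K$, then $U\mathcal C(K)$ is also Haar distributed. Therefore
\begin{equation}\label{transfer}
\|f(U)-\E f(U)\|_p\le\sup_{U_0}\|f(U_0\mathcal C(K))-g(U_0)\|_p+O(\sqrt p).
\end{equation}
The supremum is $O(\Psi(p))$ by Theorem \ref{main}. This gives \eqref{moment}, and \eqref{tail} follows as before.

\section{Applications and sharpness}

\subsection{Proofs of the corollaries}

For Corollary \ref{iso}, let $f(x)\coloneqq\min_{y\in E}\rank(x-y)$. Its sublevel sets are $\sigma$-compact, so $f$ is Borel, and it is rank-Lipschitz. It vanishes on $E$, which gives $\E f(X)\le e\|f(X)-\E f(X)\|_p$. In the same way,
$$\min_Ff-\E f(X)\le e\|f(X)-\E f(X)\|_p.$$
Adding these two bounds and using \eqref{moment} proves the corollary.

The variable in Corollary \ref{rigid}(i) is a rank-Lipschitz function of $X$ by \eqref{interlace}, so that claim is immediate.

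For (ii), let $Z\coloneqq\cN(\Phi(X),m_{i+k})$. We have $Z\ge i+k$ with probability at least $1/2$, so \eqref{moment} gives $\E Z\ge i+k-O(L\sqrt{\log N})$. On the other hand, $\lambda_i(\Phi(X))>m_{i+k}$ forces $Z<i$. The bound for this event follows from \eqref{tail} if $k\ge CL\sqrt{\log N}$, and is trivial otherwise. The event $\lambda_i(\Phi(X))<m_{i-k}$ is handled by applying the same argument to $-\Phi$.

\subsection{Lower bounds}

We prove Proposition \ref{sharp}(i) by a change of variables. Let $\mu$ be the law of the eigenangles $x_1,\dots,x_N\in[-\pi,\pi]$ of a Haar unitary matrix. Its density is proportional to $\prod_{i\ne j}|\sin\frac{x_i-x_j}2|$. Its one-point correlation function is $N/2\pi$, and its two-point function is at most $(N/2\pi)^2$.

Put $\eta\coloneqq4\pi k/N$ and $\ell\coloneqq\log(1/\eta)$; the latter is large because $k\le cN$. Define
$$\varphi(x)\coloneqq\min\left(1,\frac{\log_+(1/|x|)}\ell\right),\qquad T(x)\coloneqq x+\eta\varphi(x).$$
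Since $\eta|\varphi'|\le1/\ell$, the map $T$ is a bi-Lipschitz homeomorphism of the circle. It sends $(-\eta,\pi)$ onto $(0,\pi)$. Let $\nu$ be the law of $(T(x_i))_i$. Under $\nu$, the number of points in $(0,\pi)$ has mean $N/2+2k$. Its variance is $O(\log N)$ by Theorem \ref{haar}, since eigenvalue counts in arcs are rank-Lipschitz by interlacing. Thus the event $E$ that this number is at least $N/2+k$ has $\nu(E)\ge1/2$.

The relative entropy of $\nu$ with respect to $\mu$ is
$$\mathcal H=-\E_\mu\sum_{i\ne j}\log\left|\frac{\sin\frac{T(x_i)-T(x_j)}2}{\sin\frac{x_i-x_j}2}\right|-\E_\mu\sum_i\log T'(x_i).$$
Expand the logarithms to first order in $\eta\varphi$. The expectation of the linear term is a rotation-invariant linear functional of $\varphi$ that vanishes on constants, so it is zero by averaging over rotations. The remainder gives
$$\mathcal H\ll\eta^2N^2\iint\frac{(\varphi(x)-\varphi(y))^2}{\sin^2\frac{x-y}2}\,dx\,dy+\eta^2N\int(\varphi')^2.$$
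The radial extension of $\varphi$ to the plane has Dirichlet energy $2\pi/\ell$. By the $H^{1/2}$ trace inequality, the double integral is therefore $O(1/\ell)$. Also $\int(\varphi')^2\ll1/(\eta\ell^2)$. Hence $\mathcal H\ll k^2/\ell$. The entropy inequality
$$\nu(E)\log\frac1{\mu(E)}\le\mathcal H+\log2$$
now proves (i).

For (ii), let $f$ be the count from (i). For the stated $p$, part (i) gives $\|f(U)-\E f(U)\|_p\gg k\asymp\Psi(p)$. If $c$ is small, the term $O(\sqrt p)$ in \eqref{transfer} is at most half of this lower bound. So for some $U_0$, the rank-Lipschitz function $G\mapsto\frac12f(U_0\mathcal C(K))$ of a GUE matrix has centered $L^p$ norm $\gg\Psi(p)$.

\subsection{Sign matrices}

Finally we prove Proposition \ref{sharp}(iii). Let $s\coloneqq\lfloor\sqrt N\rfloor$ and $r\coloneqq\lfloor c\sqrt s\rfloor$, with $c$ small. By a \emph{pattern} we mean a matrix indexed by $S\times S$, for some set $S\subset\{1,\dots,N\}$ of size $s$, that has entries in $\{0,\pm1\}$, no zeros on the diagonal, and rank at most $r$.

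A matrix of rank $r'$ is determined by $r'$ suitable rows and $r'$ suitable columns. Hence there are at most $N^s\,r\,s^{2r}3^{2rs}$ patterns. A pattern has no diagonal principal submatrix of size greater than $r$. By Tur\'an's theorem, it therefore has at least $s^2/(2r)$ non-zero entries. The probability that $X$ agrees with some pattern on all of its non-zero entries is thus at most
$$N^s\,r\,s^{2r}3^{2rs}\,2^{-s^2/(2r)},$$
which tends to zero when $c$ is small.

Suppose that $X$ agrees with no pattern and that $\tr X\ge2s$. By the central limit theorem, this happens with probability $\gg1$. Let $X'$ be any sign matrix with $\tr X'\le0$. Then $X$ and $X'$ differ in at least $s$ diagonal entries, and every non-zero entry of $(X-X')/2$ agrees with $X$. If $\rank(X-X')\le r$, a principal submatrix of $(X-X')/2$ would be a pattern agreeing with $X$. Hence $\rank(X-X')>r$.

The rank distance to the set of sign matrices of non-positive trace therefore exceeds $r$ with probability $\gg1$, and vanishes with probability at least $1/2$. Its variance is $\gg r^2\asymp\sqrt N$.

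\end{document}
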